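\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dv}{div}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Gb}{\overline{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hh}{\hat h}

\begin{document}

\title[Mordell--Lang bounds polynomial in the rank]{On progressions on elliptic curves and Mordell--Lang bounds polynomial in the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
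Let $A$ be a complex abelian variety and $G$ the multiplicative group or an elliptic curve. Let $C\subset A\times G$ be a curve that dominates $G$ and is not a coset. For subgroups $\Gamma\subset A$ and $\Delta\subset G$ of ranks $r$ and $s$, we prove that $C$ has at most $(c(r+1))^{s+3}$ points in $\Gamma\times\Delta$, where $c$ depends only on $\dim A$ and $\deg C$. Earlier bounds are exponential in $r$. We also show that the $x$-coordinates of a rank $r$ subgroup of an elliptic curve include $O(r\log r)$ roots of unity, and that geometric progressions among them have length $O(r^2\log r)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve and $w$ a non-constant function on it, such as the coordinate $x$ of a Weierstrass model or of an Edwards model $x^2+y^2=1+\delta x^2y^2$. Points of $E$ are in arithmetic or geometric progression when their values under $w$ are. The arithmetic case was taken up by Bremner \cite{Br} for Weierstrass models, and by Moody \cite{Mo} and Gonz\'alez-Jim\'enez \cite{GJ} for Edwards models. The geometric case appears in \cite{BU,CM}. Long progressions are hard to find, and Bremner suggested the reason: their points tend to be linearly independent.

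This principle is now a theorem in a weak quantitative form. A progression inside a subgroup of rank $r$ has at most $c^{r+1}$ terms, by work of Garcia-Fritz and Pasten \cite{GP1,GP2,GP3} and of Harrison, Mudgal and Schmidt \cite{HMS}. Such bounds come from the uniform Mordell--Lang theorem \cite{DGH,Ku,GGK} (see \cite{HLY} for semiabelian varieties), which is exponential in the rank. So $n$ points in geometric progression are only known to span a group of rank $\gg\log n$.

Over a fixed number field, the proofs of Vojta's conjecture announced in December 2026 \cite{AAC,OAI} would give bounds independent of $r$, through \cite{CHM}. We make no use of them. No such bound can hold over all fields at once, since any $r$ values of $w$ are taken on some group of rank $r$. The problem is then the order of growth in $r$. We show that it is polynomial for patterns that come from the multiplicative group or from a second elliptic curve.

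Let $A$ be a complex abelian variety of dimension $g$ with an ample line bundle $L$. Let $G$ be $\Gm$ or a complex elliptic curve, and let $\Gb$ be $\bP^1$ or $G$ accordingly. Let $C\subset A\times G$ be an irreducible closed curve, $X$ the normalization of its closure in $A\times\Gb$, and
$$
\psi:X\to A,\qquad \varphi:X\to\Gb
$$
the projections. We assume throughout that $\varphi$ is not constant, that $C$ is not a translate of an algebraic subgroup, and that $\deg\psi^*L+\deg\varphi\le d$. For a subgroup $\Gamma\subset A(\C)$ of finite rank $r=\dim_\Q\Gamma\otimes\Q$, put
$$
\cZ(C,\Gamma)=\{z\in G(\C)\,|\,(p,z)\in C\mbox{ for some }p\in\Gamma\}.
$$
A progression in $G$ is a sequence of distinct points obtained by repeatedly translating by one element. In $\Gm$ it is a geometric progression. In the following statements $c$ depends only on $g$ and $d$. The third is our main result.

\begin{theorem}\emph{\bf (Torsion Case)}\label{teo_T}
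The set $\cZ(C,\Gamma)$ contains at most $c\,(r+1)\log(r+2)$ torsion points.
\end{theorem}

\begin{theorem}\emph{\bf (Progression Case)}\label{teo_P}
A progression contained in $\cZ(C,\Gamma)$ has length at most
\begin{itemize}
\item[(i)] $c\,(r+1)^{2}\log(r+2)$ if $G=\Gm$,
\item[(ii)] $c\,(r+1)^{3/2}\log(r+2)$ if $G$ is an elliptic curve.
\end{itemize}
\end{theorem}

\begin{theorem}\emph{\bf (General Case)}\label{teo_G}
For every subgroup $\Delta\subset G(\C)$ of finite rank $s$,
$$
\#\bigl(C\cap(\Gamma\times\Delta)\bigr)\le \bigl(c\,(r+1)\bigr)^{s+3}.
$$
\end{theorem}

The uniform Mordell--Lang theorem gives $c^{r+s+1}$ here, and we know of no earlier bound subexponential in $r$, even for $s=0$. Theorem \ref{teo_T} is optimal up to the logarithm. Section \ref{sec_app} spells out the consequences for elliptic curves and for rational points on curves of higher genus. We do not treat the additive group. In particular we do not decide the question of \cite{GJ}, whether nine is the longest arithmetic progression on an Edwards curve over $\Q$.

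The usual proofs are exponential because they cover $\Gamma\otimes\R$ by balls and cones. We cover only $\Delta\otimes\R$, and prove that points above one small ball, or far apart above one narrow cone, are almost orthogonal in $A$. For a ball this follows from Proposition \ref{prop_sum}. That estimate is related to the arithmetic Hodge index theorem and to Elkies' bound for Green functions, and its proof uses a determinant in the manner of Baker \cite{Ba}. For a cone it is Proposition \ref{prop_V}, proved by Bombieri's form \cite{Bo,BG} of Vojta's method \cite{Vo1,Vo2}, with a divisor that gives $A$ much less weight than $G$. The true order of growth remains open for $s\ge1$.\\

\noindent{\bf Question:\,} {\it For fixed $g$, $d$ and $s$, does Theorem \ref{teo_G} hold with a bound linear in $r$?}

\section{Translation into heights.}\label{sec_tr}

From now on $G$ is written additively. Implied constants, and the positive constants $c_0,c_1,\dots$, depend only on $g$ and $d$.

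Call $C$ \emph{normalized} if $A$, $G$ and $C$ are defined over $\Qb$, the polarization is principal, $\psi(X)-\psi(X)$ generates $A\ne0$, and
\begin{equation}\label{trace}
\sum_{P\in\varphi^*z}\psi(P)\quad\mbox{is a torsion point independent of $z\in\Gb$.}
\end{equation}

\begin{lemma}\label{lem_norm}
Let $Z\subset\cZ(C,\Gamma)$ be a finite set generating a group of rank at most $s$. There are a normalized curve $C'\subset A'\times G'$, with $G'$ of the same type as $G$, a group $\Gamma'\subset A'(\Qb)$, and a homomorphism $\langle Z\rangle\to G'(\Qb)$ that maps $Z$ injectively into $\cZ(C',\Gamma')$. Here $\dim A'\le g$ and $\deg C'\ll1$. The rank of $\Gamma'$ is at most $r+1$ if $G=\Gm$, and at most $r+s+1$ otherwise.
\end{lemma}

\begin{proof}
Let $m=\deg\varphi$ and let $\tau(z)$ be the sum in \eqref{trace}. The morphism $\tau:\Gb\to A$ is constant if $G=\Gm$, and is a homomorphism plus a constant otherwise. Put $\psi_1=m\psi-\tau\circ\varphi$. Its sums over the fibres of $\varphi$ vanish, and it sends the points above $\Gamma\times Z$ into a group of the stated rank. It is not constant, since every component of a set $\{mp-\tau(z)=\mathrm{const}\}$ is a one-dimensional coset.

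For a suitable basis $\omega_j$ of the invariant forms of $A$, the degree of $\psi^*L$ is the sum of the squared $L^2$ norms of the $\psi^*\omega_j$, and likewise for $\psi_1$. Now $\psi_1^*=(m-\varphi^*\varphi_*)\psi^*$, and $m^{-1}\varphi^*\varphi_*$ is an orthogonal projection on $H^0(X,\Omega^1)$. Hence $\deg\psi_1^*L\le m^2d$.

Choose a point of $X$ above $\Gamma\times\{z\}$ for each $z\in Z$. These points and all our varieties and maps are defined over a finitely generated $\Qb$-algebra. A general specialization to $\Qb$ preserves degrees and the vanishing of the fibre sums, keeps the points of $Z$ distinct, and does not increase ranks. So we may work over $\Qb$.

Let $A_1\neq0$ be generated by $\psi_1(X)-\psi_1(X)$. As the fibre sums vanish, $m\psi_1$ takes values in $A_1$. There is an isogeny $A_1\to A'$ through which $L|_{A_1}$ descends to a principal polarization. Let $\psi'$ be its composite with $m\psi_1$, and let $C'$ be the image of $(\psi',\varphi)$. The fibre sums on the normalization $X'$ of $C'$ are killed by the degree of $X\to X'$, which gives \eqref{trace}.
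\end{proof}

In the lemmas and propositions below, $C$ is normalized, all points are algebraic, $\cZ=\cZ(C,\Gamma)$, and $\rho=\max(2,\rank\Gamma)$.

Let $h$ be the absolute logarithmic Weil height. The height of a polynomial or linear equation is the projective height of its coefficients; for a list of formulas we adjoin the coefficient $1$. A sum $\sum_v$ runs over the places of a large enough number field $K$, with weights $[K_v:\Q_v]/[K:\Q]$.

\begin{lemma}\label{lem_con}
Let $W\subset\bP^i\times\bP^j$ be constructible over $\Qb$. There is a constant $c_W$ such that every non-empty fibre $W_\alpha$ contains a point $\beta$ with $h(\beta)\le c_W(1+h(\alpha))$. If $W_\alpha$ is finite, all its points satisfy this bound.
\end{lemma}

\begin{proof}
The union of the finite fibres is constructible. On a dense open part of each of its components, the affine coordinates of $\beta$ are roots of non-zero polynomials whose coefficients are fixed polynomials in $\alpha$. The second claim follows by induction on the dimension. For the first, Noetherian induction gives a constructible subset of $W$ with the same projection and finite fibres.
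\end{proof}

Let $H_0=\max(1,h_F(A),h_F(G))$, where $h_F$ is the stable Faltings height and $h_F(\Gm)=0$. We realize $A$ as a fibre of a fixed, projectively embedded, universal abelian scheme with level structure. We replace $L$ by the symmetric bundle $\cO(1)$, a bounded multiple of the polarization. The moduli point of $A$ has height $\ll H_0$ by \cite{Fa}, and so do the formulas for the group law. We write the N\'eron--Tate height of $L$ as $|p|^2=\langle p,p\rangle$. By \cite{Si},
$$
h(p)=|p|^2+O(H_0).
$$

If $G=\Gm$, let $x$ be the coordinate of $\bP^1$ and put $e=1$. If $G$ is elliptic, let $x$ be the abscissa of a Weierstrass model of height $\ll H_0$ and put $e=2$. In both cases $G$ has a canonical height $\hh=h\circ x+O(H_0)$, and $\|z\|=\hh(z)^{1/e}$ is a norm on $G(\Qb)\otimes\R$.

Fix $n_0\ll1$ larger than the square of our bound for the projective degree of $C$. By B\'ezout's theorem, $C$ is the only irreducible curve within that bound through any $n_0$ of its points. Our basic invariant is
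$$
H=H(C)=\inf\{t\ge H_0\,|\,C\mbox{ has $n_0$ points with }|p|^2+\hh(z)\le t\}.
$$

We shall quote the following results.\\

\noindent$\bullet$ {\it Gap principle} \cite[Theorem 1.2]{GGK}. Let $Y$ be an irreducible curve in a polarized abelian variety $A'/\Qb$ of dimension at least $2$, such that $Y-Y$ generates $A'$. There are $c',c''>0$, depending only on $\dim A'$ and $\deg Y$, such that at most $c''$ points of $Y$ have N\'eron--Tate height at most $c'\max(1,h_F(A'))$.

\noindent$\bullet$ {\it Absolute Siegel lemma} (\cite{Zh}, \cite[Lemme 4.7]{DP}). A homogeneous linear system over $\Qb$ in $U$ unknowns, of rank $q<U$, whose equations have height at most $t$, has a non-zero solution of height at most $\frac{q}{U-q}(t+\log U)+\log U+1$.

\noindent$\bullet$ {\it N\'eron's estimate}, in the uniform version of \cite{Ha}. Let $\Phi\in\Qb[U,W]$ be irreducible, with positive and bounded partial degrees. If $\Phi(\alpha,\beta)=0$ and $t\ge1+h(\Phi)$, then
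$$
\left|\frac{h(\alpha)}{\deg_W\Phi}-\frac{h(\beta)}{\deg_U\Phi}\right|\ll t+\sqrt{t\,h(\alpha)}.
$$

\noindent$\bullet$ {\it Eisenstein's estimate} \cite[\S11.4]{BG}. Let $\Phi(t,Y)$ have bounded degree, and let $\sum a_jt^j$ be a root of it with $\partial_Y\Phi(0,a_0)\ne0$. Then $|a_j|_v\le R_v^{j+1}$, where $R_v\ge1$ and $\sum_v\log R_v\ll1+h(\Phi)$.

\noindent$\bullet$ {\it Roth's lemma} \cite[Lemma 6.3.7]{BG}. Let $R\ne0$ be a polynomial in two variables with partial degrees at most $d_1,d_2$, and let $0<\varepsilon\le1/2$. Suppose that $d_2\le\varepsilon d_1$ and $\min_id_ih(\xi_i)\ge\varepsilon^{-1}(h(R)+8d_1)$. Then the expansion of $R$ at $(\xi_1,\xi_2)$ has a non-zero term whose exponents satisfy $l_1/d_1+l_2/d_2\le4\sqrt\varepsilon$.\\

Next we put coordinates on $X$. Let $u=x\circ\varphi$, let $M$ be its divisor of poles, and set
$$
\mu=\deg M,\qquad \lambda=\mu^{-1}\deg\psi^*L .
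$$
Write $u_*\cO_X=\bigoplus_{\alpha=1}^\mu\cO(-\kappa_\alpha)$. The genus of $X$ is bounded, so $0\le\kappa_\alpha\ll1$. The splitting provides functions $y_\alpha$ such that, for every $k$,
\begin{equation}\label{basis}
\{y_\alpha u^i\,|\,0\le i\le k-\kappa_\alpha\}\quad\mbox{is a basis of }H^0(X,kM).
\end{equation}
The ring $\cR=\bigoplus\Qb[u]y_\alpha$ has a multiplication table $y_\alpha y_\beta=\sum_\gamma c_{\alpha\beta}^\gamma(u)y_\gamma$, with $\deg c_{\alpha\beta}^\gamma\le\kappa_\alpha+\kappa_\beta-\kappa_\gamma$.

\begin{lemma}\label{lem_data}
The $y_\alpha$ can be chosen so that the following hold.
\begin{itemize}
\item[(i)] The multiplication table, and some homogeneous coordinates of $\psi$ and $\varphi$ lying in $\cR$, have degree $\ll1$ and height $\ll H$.
\item[(ii)] The branch values of $u$, and the minimal polynomials of the $y_\alpha$ over $\Qb(u)$, have height $\ll H$. For every $P\in X$,
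$$
|\psi P|^2\ll h(uP)+H,\qquad h(uP)\ll|\psi P|^2+H.
$$
\item[(iii)] If $h(uP)\ge H$, then $\lambda h(uP)\le|\psi P|^2+O\bigl(\sqrt{H\,h(uP)}\bigr)$.
\end{itemize}
\end{lemma}

\begin{proof}
By Riemann--Roch, $kM-\psi^*L$ has a non-zero section for some $k\ll1$. Multiplying by it turns the coordinates of $\psi$ into elements of $\cR$ of bounded degree, and the same applies to $\varphi$. Choose $n_0$ points of $C$ with $|p|^2+\hh(z)\le2H$. Require of a table and formulas of these degrees that they describe a smooth curve, mapped birationally onto a curve in $A\times\Gb$ within our degree bound and through these points, with $x\circ\varphi=u$. This is a constructible condition whose parameters have height $\ll H$, and every solution describes $C$. So Lemma \ref{lem_con} gives (i). Its second part gives (ii), because $u$ and $\psi$ have finite fibres.

For (iii), take two linear forms with bounded integer coefficients and no common zero on $\psi(X)$. They exist because the Chow form of $\psi(X)$ has bounded degree. Their ratio is a function $w$ on $X$ of degree $\lambda\mu$, with $h(wP)\le|\psi P|^2+O(H)$. The irreducible relation between $u$ and $w$ has height $\ll H$ by Lemma \ref{lem_con}, and N\'eron's estimate concludes.
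\end{proof}

\section{Proof of Theorem \ref{teo_T}. Torsion case.}\label{sec_T}

Let $f$ be a rational map of $\bP^1$ of degree $4$, given by a pair of binary forms of height $\ll H$, with iterates $f^{(j)}$. For $\xi\in\C_v^2\smallsetminus\{0\}$ put $\Lambda_v(\xi)=\lim4^{-j}\log|f^{(j)}(\xi)|_v$, using the maximum norm. Then $\sum_v\Lambda_v$ is the canonical height $\hh_f$. The resultant of the two forms gives, as usual,
$$
\bigl|\Lambda_v(\xi)-\log|\xi|_v\bigr|\le\gamma_v,\qquad\sum_v\gamma_v\ll H.
$$
For a binary form $R$ of degree $k$ put $\|R\|_v=\sup_\xi|R(\xi)|_v\exp(-k\Lambda_v(\xi))$.

\begin{lemma}\label{lem_forms}
\emph{(i)} The binary forms of degree $k$ have a basis $b_0,\dots,b_k$ with $\log\|b_j\|_v\le O(\gamma_v\log(k+2))$ for all $j$ and $v$.

\emph{(ii)} If $R\ne0$, the sum of $\hh_f$ over the zeros of $R$, with multiplicities, is at most $\sum_v\log\|R\|_v$.
\end{lemma}

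\begin{proof}
Since $\Lambda_v\circ f^{(j)}=4^j\Lambda_v$, both components of $f^{(j)}$ have norm at most $\exp\gamma_v$. They are coprime, so they generate all forms of degree $k\ge2\cdot4^j-1$. The largest such $j$ has $4^j>k/8$. By induction, the forms of degree $k$ are spanned by products of $O(\log(k+2))$ components of iterates, which proves (i).

By the generalized Mahler formula \cite{CT}, the sum in (ii) equals $\sum_v\int(\log|R|_v-k\Lambda_v)$, each integral being taken against the canonical probability measure of $f$.
\end{proof}

We need the gap principle in terms of $H$, and also for $G=\Gm$. The auxiliary polynomial used for this is of the kind found in \cite{AD}.

\begin{proposition}\label{prop_gap}
For some $c_0$, only $O(1)$ points $P\in\varphi^{-1}(G)$ satisfy $|\psi P|^2+\hh(\varphi P)\le c_0H$.
\end{proposition}

\begin{proof}
If $H>H_0$, this holds by the definition of $H$. So let $H=H_0$.

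If $G$ is elliptic, differences of points in a common fibre of $\varphi$ generate $A\times0$, by \eqref{trace}. Hence $C-C$ generates $A\times G$, and the gap principle applies to $C$. Note that $\max(1,h_F(A\times G))\gg H_0$, as $h_F$ is additive and bounded below. If $G=\Gm$ and $\dim A\ge2$, the gap principle applies to $\psi(X)$.

It remains to treat $G=\Gm$ with $A$ an elliptic curve. Take a Weierstrass model of $A$ of height $\ll H$. Let $w$ be the abscissa of $\psi$, and let $f$ be the map induced on abscissas by duplication. The irreducible relation $\Phi(u,w)=0$ involves both variables and has bounded degree. Let $T$ be a large integer, on which implied constants will not depend. Put $k=T^2$ and $N=2k\deg\Phi+1$. It suffices to show that, for some $T\ll1$, the affine curve $\Phi=0$ cannot have $N$ points with $h(u)+\hh_f(w)\le H/k$. Suppose it does.

We look for $R=\sum_{0\le i,j\le k}c_{ij}U^ib_j(1,W)$ such that $(U\partial_U)^lR$ vanishes at these points for $0\le l<T$. There are $\ll T^3$ equations, of height $\ll(H+T)\log T$, in more than $T^4$ unknowns. Siegel's lemma gives $(c_{ij})\neq0$ of height $\ll H+\log T$. By B\'ezout's theorem $\Phi$ divides each of these derivatives. It does not divide $U\partial_U\Phi$, so $\Phi^T$ divides $R$.

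For all but finitely many roots of unity $\zeta$, the form $\sum c_{ij}\zeta^ib_j$ is non-zero. The sum of the logarithms of its norms is $\ll H\log T$. If $uP=\zeta$ and $wP\ne\infty$, then $wP$ is a zero of multiplicity at least $T$. So Lemma \ref{lem_forms}(ii) gives
\begin{equation}\label{allsmall}
|\psi P|^2\ll H\,T^{-1}\log T
\end{equation}
for all but finitely many $P$ above roots of unity.

Let $\omega\ne0$ be an invariant form on $A$. The function $\theta=\psi^*\omega/(du/u)$ vanishes at each zero of $u$. Choose a zero $P_0$ of $u$ where $\mathrm{ord}\,\theta/\mathrm{ord}\,u$ takes its largest value $t>0$. Let $Y$ be the normalization of a component through $(P_0,P_0)$ of the curve $\{uP'=(uP)^2\}\subset X\times X$. If the image of $Y$ in $A\times A$ were a coset, the two pull-backs of $\omega$ would be proportional, and so would $\theta(P)$ and $\theta(P')$. At a point of $Y$ above $(P_0,P_0)$ we would get
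$$
\mathrm{ord}\,\theta(P)=\mathrm{ord}\,\theta(P')=t\,\mathrm{ord}\,u(P')=2t\,\mathrm{ord}\,u(P),
$$
which is false. So the image of $Y$ is a curve of bounded degree whose differences generate $A\times A$. By \eqref{allsmall} it has infinitely many points of height $\ll H\,T^{-1}\log T$. For large $T$ this contradicts the gap principle.
\end{proof}

The next estimate says that, above points of small height, a sum of $N$ values of $\psi$ is hardly longer than a sum of $N$ orthogonal vectors.

\begin{proposition}\label{prop_sum}
Let $P_1,\dots,P_N\in\varphi^{-1}(G)$ be distinct points, none of them a pole of $u$. Then
$$
\Bigl|\sum_{i=1}^N\psi P_i\Bigr|^2\ll N\sum_{i=1}^N\hh(\varphi P_i)+HN\log(2N).
$$
\end{proposition}

\begin{proof}
Call the right-hand side $S$. Let $f$ be the map induced on $x$ by $[4]$ if $G=\Gm$, and by $[2]$ otherwise, so that $\hh_f\circ x=\hh$. For $\sigma\in H^0(X,kM)$ put
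$$
\|\sigma\|_v=\sup_P|\sigma(P)|_v\exp\bigl(-k\Lambda_v(1,uP)\bigr).
$$
Let $t=\max_\alpha|y_\alpha(P)|_v\max(1,|uP|_v)^{-\kappa_\alpha}$. After enlarging the $\gamma_v$, with $\sum_v\gamma_v\ll H$ still, the multiplication table gives $t^2\le t\exp\gamma_v$. Hence $\log\|y_\alpha\|_v\le O(\gamma_v)$, with $y_\alpha$ regarded in $H^0(X,\kappa_\alpha M)$.

Take the least $k\ge\max\kappa_\alpha$ with $h^0(kM)>N$. Then $k\ll N$ and $\mu k-N\ll1$. By \eqref{basis} and Lemma \ref{lem_forms}(i), $H^0(X,kM)$ has a basis $\sigma_j$ with $\log\|\sigma_j\|_v\le O(\gamma_v\log(2N))$. Take a non-zero minor of maximal size of the matrix $(\sigma_j(P_i))$. Border it with one more column, and with the row of values at a variable point. The resulting determinant is a non-zero $\sigma\in H^0(X,kM)$ that vanishes at every $P_i$. Expanding it gives
$$
\sum_v\log\|\sigma\|_v\le k\sum_i\hh(\varphi P_i)+O(HN\log(2N))+\log(N+1)!\ll S.
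$$

Write $\dv\sigma+kM=P_1+\dots+P_N+W$, with $W$ effective of degree $\mu k-N\ll1$. The norm of $\sigma$ along $u$ is a binary form $R$ of degree $\mu k$. It vanishes on $u(W)$, and $\|R\|_v\le\|\sigma\|_v^\mu$. By Lemmas \ref{lem_forms}(ii) and \ref{lem_data}(ii), every point $Q$ of $W$ has $|\psi Q|^2\ll S$.

Finally, $\psi$ sums to zero on $\dv\sigma$ by Abel's theorem. It sums to a torsion point on $M$, which is a multiple of a fibre of $\varphi$. Therefore $|\sum\psi P_i|=|\sum_{Q\in W}\psi Q|\ll\sqrt S$.
\end{proof}

\begin{proposition}\label{prop_ball}
For some $c_1$, the number of $z\in\cZ$ with $\hh(z)\le c_1H/\rho$ is $\ll\rho\log\rho$.
\end{proposition}

\begin{proof}
Take $c_1\le c_0$, and above each such $z$ choose $P$ with $\psi P\in\Gamma$. By Proposition \ref{prop_gap}, after discarding $O(1)$ points we have $|\psi P|^2\ge c_0H/2$ and $uP\ne\infty$. Consider $N$ of the remaining points.

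The mean of $|\langle\xi,p\rangle|$ over the unit vectors $\xi$ of $\Gamma\otimes\R$ is $\gg|p|/\sqrt\rho$. So some $\xi$ has $\sum_i|\langle\xi,\psi P_i\rangle|\gg N\sqrt{H/\rho}$. Keeping the terms of one sign, we obtain a subset whose sum has length $\gg N\sqrt{H/\rho}$. Proposition \ref{prop_sum}, applied to this subset, gives
$$
N^2H/\rho\ll c_1N^2H/\rho+HN\log(2N),
$$
with a constant independent of $c_1$. For small $c_1$ we get $N\ll\rho\log(2N)$, and so $N\ll\rho\log\rho$.
\end{proof}

Torsion points have height zero. Thus Theorem \ref{teo_T} follows from Proposition \ref{prop_ball} and Lemma \ref{lem_norm} with $s=0$.

\section{Proof of Theorem \ref{teo_P}. Progression case.}\label{sec_P}

Fix a subgroup $\Delta\subset G(\Qb)$. For $z\in\Delta$, the translate $C-(0,z)$ is again normalized, with the same degree. Let $H(z)\ge1$ be its invariant. Replacing $C$ by such a translate only shifts $\cZ$ by an element of $\Delta$. So we may assume
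\begin{equation}\label{origin}
H\le2H(z)\quad\mbox{for all }z\in\Delta.
\end{equation}

\begin{proposition}\label{prop_move}
Assume \eqref{origin}. For some $c_2$ and every $z\in\Delta$, the number of $z'\in\cZ$ with $\hh(z'-z)\le c_2(H+\hh(z))/\rho$ is $\ll\rho\log\rho$.
\end{proposition}

\begin{proof}
Some $P$ satisfies $|\psi P|^2+\hh(\varphi P-z)\le2H(z)$. By Lemma \ref{lem_data}(ii) and \eqref{origin}, $\hh(\varphi P)\ll H(z)$. Hence $H+\hh(z)\ll H(z)$, and we apply Proposition \ref{prop_ball} to $C-(0,z)$.
\end{proof}

Now let $z_0+iz_1$, for $0\le i<N$, be a progression in $\cZ$. By Lemma \ref{lem_norm} with $s=2$, we may assume that $C$ is normalized and $\rho\le r+3$. We may also assume \eqref{origin} for the group generated by $z_0$ and $z_1$.

One end $z$ of the progression has $\|z\|\ge(N-1)\|z_1\|/2$. Every term within $(c_2/\rho)^{1/e}(N-1)/2$ steps of $z$ is therefore counted by Proposition \ref{prop_move}. It follows that $N\ll\rho^{1+1/e}\log\rho$, which is Theorem \ref{teo_P}.

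\section{Proof of Theorem \ref{teo_G}. General case.}\label{sec_G}

Proposition \ref{prop_move} controls points of comparable height. To limit the number of different heights we use the following inequality. Its hypotheses concern only the images in $G$, and its conclusion only the images in $A$.

\begin{proposition}\label{prop_V}
There is $c_3$ with the following property. Let $0<\eta\le1/4$ be rational, let $n$ be a positive integer, and put $\nu=n^e$. Suppose that $P,Q\in\varphi^{-1}(G)$ satisfy
$$
\hh(\varphi P)\ge c_3\eta^{-3}H,\qquad\nu\ge\eta^{-2},\qquad\hh(\varphi Q-n\varphi P)\le\eta\nu\,\hh(\varphi P).
$$
Then $|\langle\psi P,\psi Q\rangle|\ll\sqrt\eta\,|\psi P|\,|\psi Q|$.
\end{proposition}

\begin{proof}
Write $h_P=\hh(\varphi P)$ and $h_Q=\hh(\varphi Q)$. The triangle inequality gives $h_Q\asymp\nu h_P$. For large $c_3$, Lemma \ref{lem_data}(ii) gives $|\psi P|^2\asymp h_P$ and $|\psi Q|^2\asymp h_Q$. It also shows that $uP$ and $uQ$ avoid $0$, $\infty$, the branch values of $u$, and the zeros of the discriminants of the minimal polynomials of the $y_\alpha$.\\

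\noindent$\bullet$ {\it The divisor.} Subscripts $1,2$ denote pull-backs from the factors of $X\times X$. Fix a sign, and put $\beta=\psi_1\pm\psi_2$ and $B=\beta^*L$. If $G$ is elliptic, put $b=n$, $\beta'=x\circ(\varphi_1+\varphi_2)$ and $B'=\beta'^*\cO(1)$. If $G=\Gm$, put $b=0$ and omit $\beta'$ and $B'$. Choose a rational $a>0$ with $\eta\nu/4\le\lambda^2a^2\le\eta\nu/2$, and define
\begin{gather*}
\cP=B-\lambda(M_1+M_2),\qquad V_0=(\nu+b)M_1+(1+b)M_2-bB',\\
V=V_0+\eta\nu M_1-a\cP.
\end{gather*}

The class of $\cP$ lies in $\psi^*H^1(A)\otimes\psi^*H^1(A)$, and $\varphi_*\psi^*=0$ on $H^1(A)$ by \eqref{trace}. So $\cP$ is orthogonal to every class pulled back from $\Gb\times\Gb$, in particular to $M_1$, $M_2$ and $V_0$. From $B^2\ge0$ we get $\cP^2\ge-2\lambda^2\mu^2$.

If $G$ is elliptic, then $V_0\equiv(\varphi_2-n\varphi_1)^*(2[0])$ by the theorem of the cube, so $V_0^2=0$. If $G=\Gm$, then $V_0^2=2n\mu^2$. In both cases $V_0M_1=\mu^2$ and $V_0M_2=\nu\mu^2$. Hence
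\begin{equation}\label{inter}
V^2\ge V_0^2+\eta\nu\mu^2,\qquad VM_2=(1+\eta)\nu\mu^2,\qquad VM_1=\mu^2.
\end{equation}
Let $k$ be a sufficiently divisible integer, large in terms of all the data. Then $kV=D_1M_1+D_2M_2-kaB-kbB'$, where
$$
D_1=k\bigl((1+\eta)\nu+b+\lambda a\bigr)\ll k\nu,\qquad D_2=k(1+b+\lambda a)\ll k\sqrt\nu .
$$

\noindent$\bullet$ {\it A small section.} By \eqref{basis}, a section of $D_1M_1+D_2M_2$ is uniquely a combination of terms $y_{\alpha,1}y_{\alpha',2}\,u_1^iu_2^j$, with $(i,j)\in[0,D_1]\times[0,D_2]$. Let $\Pi$ be this rectangle if $G$ is elliptic. If $G=\Gm$, let $\Pi$ be the hexagon cut out of it by
$$
i+nj\ge kn,\qquad(D_1-i)+n(D_2-j)\ge kn .
$$
Let $\theta_\iota$ run through the products of the $ka$-th power of a coordinate of $\beta$ with the $kb$-th power of a coordinate of $\beta'$. These $O(1)$ sections generate $kaB+kbB'$. Consider the space of tuples $(F_\iota)$ of sections of $D_1M_1+D_2M_2$, with exponents in $\Pi$, such that
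\begin{equation}\label{system}
F_\iota\theta_{\iota'}=F_{\iota'}\theta_\iota\quad\mbox{for all }\iota,\iota'.
\end{equation}
Each such tuple has the form $(\sigma\theta_\iota)$ for a global section $\sigma$ of $kV$.

By Riemann--Roch, $h^0(kV)\ge k^2V^2/2-o(k^2)$, since $V(M_1+M_2)>0$. If $G$ is elliptic, every $\sigma$ gives a tuple. If $G=\Gm$, let $\mathfrak a$ be the ideal sheaf on $\bP^1\times\bP^1$ generated at $(0,0)$ by the $u_1^iu_2^j$ with $i+nj\ge kn$, generated at $(\infty,\infty)$ by the same monomials in $1/u_1,1/u_2$, and trivial elsewhere. If $\sigma$ lies in the pull-back of $\mathfrak a$, so do all the $\sigma\theta_\iota$, and their exponents then lie in $\Pi$. This requirement amounts to at most $\mu^2nk(k+1)=k^2V_0^2/2+o(k^2)$ linear conditions. In both cases, by \eqref{inter}, the space of tuples has dimension at least $k^2\eta\nu/4$.

By Lemma \ref{lem_data}(i) and the addition formulas, $\beta$ and $\beta'$ are given at the generic point by coordinates in $\cR\otimes\cR$ of bounded degree and height $\ll H$. Substituting them turns \eqref{system} into a linear system in $\ll D_1D_2\ll k^2\nu^{3/2}$ unknowns. Its equations have height $\ll k(a+b)H\ll k\sqrt\nu H$. Siegel's lemma yields a non-zero tuple $F=(\sigma\theta_\iota)$ whose coefficients have height
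\begin{equation}\label{hF}
h(F)\ll k\nu H/\eta .
\end{equation}

\noindent$\bullet$ {\it Non-vanishing.} Let $R(u_1,u_2)$ define the push-forward of $\dv\sigma$ to $\bP^1\times\bP^1$. By \eqref{inter}, its partial degrees are at most
$$
d_1=k(1+\eta)\nu\mu^2,\qquad d_2=k\mu^2.
$$
It divides the norm of any non-zero $F_\iota$. That norm is a determinant of order $\mu^2$, of degree $\ll k\nu$ and height $\ll h(F)+H+k\nu$. So $h(R)\ll k\nu H/\eta$ by Gelfond's inequality \cite[\S1.6]{BG}.

Both $d_1h(uP)$ and $d_2h(uQ)$ are $\gg k\nu h_P$. For large $c_3$, Roth's lemma therefore applies at $(uP,uQ)$ with $\varepsilon=\eta^2$. Now $t_1=u_1/uP-1$ and $t_2=u_2/uQ-1$ are local parameters at $(P,Q)$, and $\sigma$ divides $R$ in the local ring. Among the monomials $t_1^{l_1}t_2^{l_2}$ in a local expansion of $\sigma$, choose one with $l_1/d_1+l_2/d_2$ least. This quantity is at most $4\eta$, so
\begin{equation}\label{index}
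l_1\ll k\eta\nu,\qquad l_2\ll k\eta .
\end{equation}

\noindent$\bullet$ {\it The height inequality.} Let $F_\iota^*$ be the coefficient of $t_1^{l_1}t_2^{l_2}$ in the function $F_\iota$. By the minimality of the monomial, $F^*=(F^*_\iota)$ is a non-zero multiple of $(\theta_\iota(P,Q))$. Thus
\begin{equation}\label{left}
h(F^*)=ka\,h(\beta(P,Q))+kb\,h(\beta'(P,Q)).
\end{equation}
We bound $F^*$ place by place. For the $y_\alpha$ we use Eisenstein's estimate at $P$ and at $Q$. For the powers of $u$ we use $u_1^i=(uP)^i(1+t_1)^i$ and its analogue at $Q$. The result is
$$
h(F^*)\le\Sigma+h(F)+O\bigl((l_1+1)h_P+(l_2+1)h_Q+D_1+D_2\bigr),
$$
where
$$
\Sigma=\sum_v\max_{(i,j)\in\Pi}\bigl(i\log|uP|_v+j\log|uQ|_v\bigr).
$$
By \eqref{hF} and \eqref{index}, this gives $h(F^*)\le\Sigma+O(k\eta\nu h_P)$.

If $G$ is elliptic, then $\Sigma=D_1h(uP)+D_2h(uQ)$, and
$$
(\nu+n)h_P+(1+n)h_Q-n\,\hh(\varphi P+\varphi Q)=\hh(\varphi Q-n\varphi P).
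$$
If $G=\Gm$, then $\Pi$ is the Minkowski sum of $[0,D_1-kn]\times[0,D_2-k]$ and the segment from $(kn,0)$ to $(0,k)$, so
$$
\Sigma=(D_1-kn)h_P+(D_2-k)h_Q+k\,\hh(\varphi Q-n\varphi P).
$$
Compare with \eqref{left} and pass to canonical heights, which costs $O(k\nu H)$. In both cases we find
$$
a\,|\psi P\pm\psi Q|^2\le\lambda a(h_P+h_Q)+\hh(\varphi Q-n\varphi P)+O(\eta\nu h_P).
$$
By Lemma \ref{lem_data}(iii), we may replace $\lambda a(h_P+h_Q)$ by $a(|\psi P|^2+|\psi Q|^2)$, with an error $\ll a\sqrt{H\nu h_P}\ll\eta\nu h_P$. Hence $\pm2a\langle\psi P,\psi Q\rangle\le O(\eta\nu h_P)$ for both signs. Since $a\asymp\sqrt{\eta\nu}$ and $|\psi P||\psi Q|\asymp\sqrt\nu\,h_P$, the proposition follows.
\end{proof}

We can now prove Theorem \ref{teo_G}. If $G$ is elliptic and $s>r$, it follows from the bound $c^{r+s+1}$ of \cite[Theorem 1.1]{GGK}, so we exclude that case. As $\deg\varphi\le d$, it suffices to bound the size of a finite set $Z\subset\cZ\cap\Delta$. By Lemma \ref{lem_norm} we may assume that $C$ is normalized, that $\Delta\subset G(\Qb)$, and that $\rho\le2r+2$. We may also assume \eqref{origin}.

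Take $\eta=c_4/\rho$ with $c_4\le\min(c_2,1/2)$ rational, and so small that Proposition \ref{prop_V} bounds the cosine of the angle between $\psi P$ and $\psi Q$ by $(2\rho)^{-1/2}$ in absolute value. Put $\delta=\eta^{1/e}/2$. By Proposition \ref{prop_move}, each set
$$
\{z'\in Z\,|\,\|z'-z\|\le2\delta\max(H^{1/e},\|z\|)\},\qquad z\in Z,
$$
has $\ll\rho\log\rho$ elements. We call these sets balls, and cover $Z$ by them.\\

\noindent$\bullet$ {\it Points with $\hh(z)\le H$.} By the volume argument in $\Delta\otimes\R$, at most $(1+1/\delta)^s$ balls suffice.\\

\noindent$\bullet$ {\it Points with $\hh(z)>H$.} These occur only if $s\ge1$. The volume argument, applied to a shell of half-width $\delta/4$, divides the unit sphere into at most $2s(1+4/\delta)^{s-1}$ parts of diameter at most $\delta$. Consider the cone over one part.

Let $z,z'\in Z$ lie in this cone, with $\hh(z)\ge c_3\eta^{-3}H$ and $\|z'\|\ge\eta^{-2}\|z\|$. For $n=\lceil\|z'\|/\|z\|\rceil$ we have
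$$
\|z'-nz\|\le(\delta+1/n)\,n\|z\|\le\eta^{1/e}n\|z\|.
$$
So Proposition \ref{prop_V} applies to points above $z$ and $z'$. A chain of $J$ points of $Z$, each related to the next in this way, therefore gives $J$ unit vectors in $\Gamma\otimes\R$ whose mutual products have absolute value at most $(2\rho)^{-1/2}$. Their Gram matrix has trace $J$ and rank at most $\rho$. The sum of the squares of its entries is thus at least $J^2/\rho$, and it is at most $J+J^2/(2\rho)$. Hence $J\le2\rho$.

Build such a chain greedily, and add the range $H<\hh(z)<c_3\eta^{-3}H$. We see that the norms of the points in the cone lie in $\ll\rho$ intervals $[t,\eta^{-2}t]$. They therefore lie in $\ll\delta^{-1}\rho\log\rho$ intervals $[t,(1+\delta)t]$. Two points of the cone with norms in one such interval satisfy $\|z'-z\|\le2\delta\|z\|$, so each interval needs only one ball.\\

Altogether $Z$ is covered by at most $c_5^{s+1}\delta^{-s}\rho\log\rho$ balls, and
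$$
\#Z\le c_6^{s+1}\rho^{\,s/e+2}(\log\rho)^2\le\bigl(c_7(r+1)\bigr)^{s+3}.
$$
This completes the proof of Theorem \ref{teo_G}.

\section{Some applications}\label{sec_app}

We first return to the setting of the introduction.

\begin{corollary}
Let $E$ be a complex elliptic curve, $w$ a non-constant function on $E$ of degree at most $d$, and $\Gamma\subset E(\C)$ a subgroup of rank $r$. For some $c=c(d)$, the set $w(\Gamma)$ contains
\begin{itemize}
\item[(i)] at most $c(r+1)\log(r+2)$ roots of unity,
\item[(ii)] no geometric progression with more than $c(r+1)^2\log(r+2)$ distinct terms,
\item[(iii)] at most $(c(r+1))^{s+3}$ elements of any subgroup of $\C^*$ of rank $s$.
\end{itemize}
\end{corollary}

\begin{proof}
The only connected one-dimensional subgroups of $E\times\Gm$ are the two factors. So the graph of $w$ is not a coset, and the three theorems apply to it.
\end{proof}

The coordinate $x$ has degree $2$ on Weierstrass, Edwards and quartic models, so for all of them $c$ is absolute. Part (ii) also bounds orbit segments of a non-parabolic M\"obius transformation, which is conjugate to a multiplication. The bound for these in \cite{GP3} is $c^{r+1}$.

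\begin{corollary}
For $i=1,2$, let $w_i$ be a non-constant function of degree at most $d$ on a complex elliptic curve $E_i$, and let $\Gamma_i\subset E_i(\C)$ have rank $r_i$. Suppose that $w_1$ and $w_2$ have different sets of branch values. Then, for some $c=c(d)$,
$$
\#\bigl(w_1(\Gamma_1)\cap w_2(\Gamma_2)\bigr)\le\bigl(c(r_1+1)\bigr)^{r_2+3}.
$$
If $r_2=0$, the bound $c(r_1+1)\log(r_1+2)$ holds.
\end{corollary}

\begin{proof}
As in \cite{GP2}, where the bound is exponential in both ranks, consider the curve $w_1=w_2$ in $E_1\times E_2$. It has bounded degree, and each component dominates both factors. A component that is a coset would be \'etale over both, which would force the branch values to agree. So Theorems \ref{teo_T} and \ref{teo_G} apply to every component.
\end{proof}

\begin{corollary}
Let $X$ be a smooth projective curve of genus $g\ge2$ over a number field $K$, with Jacobian $J$. Suppose that $X$ has a $K$-morphism of degree $m\ge1$ to an elliptic curve $E$ over $K$. Then
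$$
\#X(K)\le\bigl(c\,(1+\rank J(K))\bigr)^{3+\rank E(K)},
$$
where $c$ depends on $g$ and $m$ but not on $K$.
\end{corollary}

\begin{proof}
If $X(K)\ne\varnothing$, use a rational point to embed $X$ in $J\times E$. The image has degree $g+m$, and it is not a coset because $g\ge2$. Apply Theorem \ref{teo_G} with $\Gamma=J(K)$ and $\Delta=E(K)$.
\end{proof}

\end{document}
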